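\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wJ}{\widetilde{J}}
\newcommand{\wS}{\widetilde{S}}
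\newcommand{\ha}{\hat{a}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Line solitons at zero and positive temperature]{Stability of line solitons for the two-dimensional \\ Toda lattice at zero and positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-dimensional Toda lattice is a semi-discrete wave equation whose long wave limit is the KP-II equation. Mizumachi has shown that its line solitons are linearly stable. We prove that line solitons of every amplitude, and all parallel multi-solitons, are nonlinearly stable under perturbations of arbitrary finite energy. We also prove that a line soliton keeps its shape for all time when it is perturbed by thermal noise which fills the whole lattice. The latter estimate is uniform in the thermodynamic limit.
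\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
The two-dimensional Toda lattice
\begin{equation}\label{eq:toda}
\pd_t^2q_n-\pd_y^2q_n=e^{q_{n-1}-q_n}-e^{q_n-q_{n+1}}
\quad\text{for $t\in\R$ and $(n,y)\in\Z\times\R$}
\end{equation}
describes a row of elastic strings coupled by exponential springs. It is integrable \cite{Mik}. It extends the Toda chain to two dimensions in the way that the KP-II equation \cite{KP} extends the KdV equation, and it reduces to KP-II for long waves. We write
$$u=(q,p),\quad p=\pd_tq,\quad r_n=q_n-q_{n+1},\quad a_n=e^{r_n/2},\quad W(r)=e^r-1-r.$$
The energy is $\sum_n\int\{\frac12p_n^2+\frac12(\pd_yq_n)^2+W(r_n)\}\,dy$, and the energy of $u$ relative to another state $v$ is
\begin{equation}\label{eq:D}
\cD(u|v)=\sum_n\int\Bigl\{\frac12(p_n-p^v_n)^2+\frac12(\pd_yq_n-\pd_yq^v_n)^2+e^{r^v_n}W(r_n-r_n^v)\Bigr\}\,dy.
\end{equation}
The restriction of $u$ to a line $y=\mathrm{const}$ will be recorded by the pair of sequences $J(u)=(a,p)$. The vacuum is $J_0=(1,0)$.

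For $\kappa>0$ and $X\in\R$, let $S_X=(a^X,p^X)$ be given by
\begin{equation}\label{eq:soliton}
\begin{split}
(a_n^X)^2&=1+\sinh^2\kappa\,\sech^2\kappa(n-X),\\
p_n^X&=\sinh\kappa\,\{\tanh\kappa(n-X)-\tanh\kappa(n-1-X)\}.
\end{split}
\end{equation}
With $X=t\sinh\kappa/\kappa$, this is a soliton of the Toda chain and a line soliton of \eqref{eq:toda}. Oblique line solitons are its images under Lorentz transformations of $(t,y)$. See \cite{BW} for the soliton solutions of \eqref{eq:toda}.

We first recall what is known in one dimension. The stability of KdV solitons and multi-solitons follows from their variational characterization \cite{Be,MS,KV}. A lattice has no continuous translation symmetry, so the conserved quantity that serves as the constraint for a KdV soliton is missing. Friesecke and Pego \cite{FP} used linear decay in exponentially weighted spaces instead. Along these lines, the stability of Toda solitons was proved in \cite{MP,Mi09} and that of multi-solitons in \cite{BHW}.

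In two dimensions the amplitude and the position of a line soliton vary along its crest. For KP-II, Mizumachi and Tzvetkov \cite{MT} treated perturbations which are periodic in $y$. Mizumachi \cite{Mi15,Mi18} proved stability in $\R^2$ for small perturbations which are localized or are $x$-derivatives, by deriving a system of Burgers equations for the crest. Pompili \cite{Po} gave another approach through the B\"acklund transformation. It was suggested in \cite{Mi18} that other two-dimensional long wave models should behave in the same way, and this was confirmed for small Benney--Luke waves and localized perturbations in \cite{MSh}. For lattices, the results known to us are linear. Mizumachi \cite{Mi25} proved linear stability of the line solitons of \eqref{eq:toda} in a weighted space, and Yamazaki \cite{Ya} proved linear stability of line solitary waves in two-dimensional Fermi--Pasta--Ulam lattices.

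In all of these nonlinear results the perturbation is square integrable and small, so that the soliton eventually leaves it behind. A soliton in a real medium travels through fluctuations which are present everywhere and never die out. In this paper we settle the nonlinear stability problem for \eqref{eq:toda} in both situations.

We identify $J=(a,p)$ with the Jacobi matrix
$$(J\psi)_n=a_n\psi_{n+1}+a_{n-1}\psi_{n-1}+p_n\psi_n$$
and put
$$\|J-J'\|^2=\sum_n\{(a_n-a_n')^2+(p_n-p_n')^2\},\qquad
E(J)=\sum_n\Bigl\{\frac12p_n^2+W(2\log a_n)\Bigr\}.$$
Given $\kappa_1^\pm>\dots>\kappa_{m_\pm}^\pm>0$, let $\cM$ be the set of all $J$ whose eigenvalues outside $[-2,2]$ are $\pm2\cosh\kappa_j^\pm$ and whose energy is $E(J)=\sum_{j,\pm}(\sinh2\kappa_j^\pm-2\kappa_j^\pm)$. This is the manifold of multi-soliton profiles with $m_+$ solitons moving to the right and $m_-$ moving to the left. For $(m_+,m_-)=(1,0)$ it is $\{S_X\mid X\in\R\}$. Let $\cH$ be the energy space of $(q,p)$ with $r,\pd_yq,p\in L^2(\Z\times\R)$, where $q$ is taken modulo constants.

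\begin{theorem}\label{thm:energy}
Let $S(t)$ be a $y$-independent solution of \eqref{eq:toda} with $J(S(0))\in\cM$, and let $u(t)$ be a solution with $u(0)-S(0)\in\cH$. Then for every $t\in\R$,
\begin{equation}\label{eq:OS}
\int_\R\Bigl\{\dist\bigl(J(u(t,\cdot,y)),\cM\bigr)^2+\|\pd_yq(t,\cdot,y)\|_{\ell^2}^2\Bigr\}\,dy\le C\,\cD(u(0)|S(0)).
\end{equation}
The constant $C$ depends only on the $\kappa_j^\pm$.
\end{theorem}

There is no smallness assumption in Theorem~\ref{thm:energy}. Its first consequence below is the usual modulational form of stability. The second concerns perturbations which do not decay along the crest.

\begin{corollary}\label{cor:mod}
\emph{(i)} Let $(m_+,m_-)=(1,0)$ and let $\cD=\cD(u(0)|S(0))$ be sufficiently small. Then there exists $X(t,y)$ such that for every $t\in\R$,
$$\int_\R\Bigl\{\|J(u(t,\cdot,y))-S_{X(t,y)}\|^2+(\pd_yX)^2+\Bigl(\pd_tX-\frac{\sinh\kappa}{\kappa}\Bigr)^2\Bigr\}\,dy\le C\cD.$$
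\emph{(ii)} Let $\cM$ be arbitrary and $u(0)-S(0)=(w_0,w_1)\in H^1_{loc}(\R;\ell^2)\times L^2_{loc}(\R;\ell^2)$. Let $e_0(y)$ be the sum of $\|w_0(\cdot,y)\|_{\ell^2}^2$ and the density of $\cD(u(0)|S(0))$, and let $e(t,y)$ be the integrand of \eqref{eq:OS}. Then
$$\sup_{t\in\R}\,\limsup_{R\to\infty}\frac1{2R}\int_{-R}^Re(t,y)\,dy\le C\limsup_{R\to\infty}\frac1{2R}\int_{-R}^Re_0(y)\,dy.$$
\end{corollary}

Our main result concerns thermal noise. Consider \eqref{eq:toda} on $\Z_N\times\T_L$, where $\Z_N=\Z/N\Z$ and $\T_L=\R/L\Z$. Let $\mu$ be the Gibbs measure at temperature $T$, formally $\exp(-\text{energy}/T)\,dq\,dp$. Under $\mu$, each $p_n$ is a white noise in $y$. The measure and the flow are constructed in Section~\ref{sec:gibbs}. Fix $\kappa>0$ and periodize the soliton by
$$s_X=\sum_{k\in\Z}(S_X-J_0)(\cdot+kN),\qquad X\in\R/N\Z.$$
The corresponding $y$-independent state $\bar S$ at $X=0$ is defined by
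$$\bar p_n=\sum_{k\in\Z}p^0_{n+kN},\qquad \bar r_n=\sum_{k\in\Z}2\log a^0_{n+kN}-\frac{2\kappa}N.$$
The constant is subtracted so that $\sum_n\bar r_n=0$. By a \emph{path} we mean a piecewise constant map $\gamma:\T_L\to\Z_N$ with finitely many jumps, each of size $\pm1$.

\begin{theorem}\label{thm:thermal}
For every $\kappa>0$ there exist positive constants $T_0$, $N_0$ and $C$ with the following property. Suppose that $T\le T_0$, $N\ge N_0$, $L\ge1$ and
$$\eps:=\sqrt T+\frac1N+\frac{\log N}L\le1.$$
Let $u(t)$ be the solution of \eqref{eq:toda} with $u(0)=\bar S+\xi_0$, where $\xi_0$ has law $\mu$. Then for every $t\in\R$ one can couple $u(t)$ with a state $\xi$ of law $\mu$, a measurable function $X:\T_L\to\R/N\Z$ and a path $\gamma$ so that
\begin{equation}\label{eq:TS}
\bE\,\frac1L\int_{\T_L}\Bigl\{\|J(u(t))-J(\xi)-s_{X(y)}\|^2+\|\pd_yq(t)-\pd_yq^\xi\|_{\ell^2}^2\Bigr\}\,dy\le C\eps,
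\end{equation}
and, for all $R>0$ and $m\in\Z_N$,
\begin{gather}
\label{eq:crest}
\bE\,\#\{\text{jumps of }\gamma\}\le CL,\qquad
\bE\,\frac1L\bigl|\{y\mid\dist(X(y),\gamma(y))>R\}\bigr|\le C(\sqrt\eps+e^{-2\kappa R}),\\
\label{eq:quiet}
\bE\,\frac1L\int_{\T_L}|a^\xi_{\gamma(y)+m}(y)-1|\,dy\le C\eps.
\end{gather}
\end{theorem}

\begin{remark}
The estimate \eqref{eq:TS} says that at every time the solution is again thermal noise plus one modulated soliton. The error is summed over all $N$ sites and is not divided by $N$, although the noise occupies every site and has infinite energy. At fixed $T$ we may let $N,L\to\infty$ with $\log N=o(L)$, and then $\eps\to\sqrt T$.
\end{remark}

\begin{remark}
On a very large lattice the noise itself contains short pieces that look like solitons. By \eqref{eq:crest}, the solitons in \eqref{eq:TS} are not scattered pieces of this kind. They line up along one closed crest $\gamma$, and by \eqref{eq:quiet} the noise is small there. In particular, \eqref{eq:TS} and \eqref{eq:quiet} give a statement which does not involve $\xi$. If $s^a_X$ is the first component of $s_X$, then
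$$\sup_{t,m}\ \bE\,\frac1L\int_{\T_L}\bigl|a_{\gamma(y)+m}(t,y)-1-s^a_{X(y)}(\gamma(y)+m)\bigr|\,dy\le C\sqrt\eps .$$
\end{remark}

\begin{remark}
Our theorems give orbital stability. We do not prove that radiation separates from the soliton as $t\to\infty$, as is done for KP-II in \cite{Mi15,Mi18}, and we do not treat multi-solitons with non-parallel crests. We also do not prove Theorem~\ref{thm:thermal} for KP-II itself. Our argument would need a flow on tori which preserves white noise and the Floquet trace used below. See \cite{KMV} for the white noise flow of KdV.
\end{remark}

Let us describe the method. It is variational, and it uses neither modulation equations nor linear decay. The Lax operator of \eqref{eq:toda} is the discrete heat operator $2\pd_y-J$, in which $y$ plays the role of time. The growth factor $Z$ of its solutions across the $y$-axis is conserved in $t$, and it replaces the missing constraint. It has two further properties. First, $\log Z$ is at most one half of the integral in $y$ of the largest eigenvalue of $J$. On each line this eigenvalue is controlled by the energy, and solitons are the extremal profiles. Secondly, $Z$ is the partition function of a directed polymer, so $\log Z$ is a convex function of $(r,p)$. This gives a sharp lower bound at $t=0$. The two bounds together prove Theorem~\ref{thm:energy}.

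At positive temperature we replace the energy by the relative entropy with respect to $\mu$, which is also conserved. A transport inequality then writes $u(t)$ as a Gibbs sample plus a remainder whose energy per unit length is at most that of one soliton, up to a small error. H\"older's inequality on the space of polymer paths shows that the Gibbs sample contributes little to $\log Z$. Hence the remainder has to produce the eigenvalue of the soliton with no energy to spare, and it must be a soliton.

Several ingredients come from earlier work. The energy identity of Section~\ref{sec:line} is a step of the Killip--Simon sum rule \cite{KS}, proved by the commutation method \cite{De,GT}. The use of spectral data as constraints is close to \cite{MS,KV}, and stability estimates for the lowest eigenvalue of a Schr\"odinger operator are in \cite{CFL}. Bounding the growth of a heat equation by the top eigenvalue, with the soliton as the optimal potential, is familiar from the upper tail of the KPZ equation \cite{GLT}. The transport inequality is due to \cite{Ta,BL,CE}, and the construction of the flow follows \cite{Bo,MV}.

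The paper is arranged as follows. Section~\ref{sec:prelim} collects the properties of the Lax pair. In Section~\ref{sec:line} we prove a coercive energy estimate on a single line. Theorem~\ref{thm:energy} and Corollary~\ref{cor:mod} are proved in Section~\ref{sec:thm1}. Section~\ref{sec:gibbs} deals with the Gibbs measure, and in Section~\ref{sec:Z} we estimate the partition function in the presence of noise. Theorem~\ref{thm:thermal} is proved in Section~\ref{sec:thm2}.

We write $A\lesssim B$ if $A\le CB$. Unless stated otherwise, constants depend only on the soliton parameters. For a bounded self-adjoint operator $J$, we denote the top of its spectrum by $\lambda(J)$.
\bigskip

\section{Preliminaries}
\label{sec:prelim}
Let
$$(M\psi)_n=\frac12\bigl(a_{n-1}\psi_{n-1}-a_n\psi_{n+1}+(\pd_yq_n)\psi_n\bigr).$$
Comparing entries, we see that \eqref{eq:toda} gives $\pd_tJ-2\pd_yM=[M,J]$. Let $U(y_1,y_0)$ be the propagator of $2\pd_y\psi=J\psi$. For smooth solutions of \eqref{eq:toda} it follows that
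\begin{equation}\label{eq:lax}
\pd_tU(y_1,y_0)=M(y_1)U(y_1,y_0)-U(y_1,y_0)M(y_0).
\end{equation}
For $y$-independent solutions $M$ is skew-adjoint. The spectrum of $J$ and $E(J)$ are then conserved, and normalized eigenvectors can be chosen to satisfy $\pd_t\phi=M\phi$ (see \cite{Te}).

Since $J$ is self-adjoint, $\pd_y\|\psi\|^2\le\lambda(J)\|\psi\|^2$, and
\begin{equation}\label{eq:lognorm}
\log\|U(y_1,y_0)\|\le\frac12\int_{y_0}^{y_1}\lambda(J(y))\,dy\quad\text{for $y_0<y_1$.}
\end{equation}
Expanding $U$ in the off-diagonal part of $J$, we obtain
\begin{equation}\label{eq:path}
U(y_1,y_0)_{n'n}=\int\exp\Bigl(\frac12\int_{y_0}^{y_1}p_{\gamma(y)}(y)\,dy+\frac12\sum_{\text{jumps}}r\Bigr)\,d\gamma .
\end{equation}
Here $\gamma$ runs over nearest neighbour paths from $n$ to $n'$. A jump across the bond $(k,k+1)$ at height $y$ contributes $r_k(y)$ to the sum. On paths with a given sequence of $j$ steps, $d\gamma$ is $2^{-j}$ times Lebesgue measure in the jump heights. What matters is that $d\gamma$ is a fixed positive measure and that the exponent is linear in $(r,p)$.

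We will also use an elementary inequality. Put $f(a)=W(2\log a)$.

\begin{lemma}\label{lem:cost}
Let $a=e^{r/2}$, $A=e^{\rho/2}$ and $\ha=1+(a-\max\{A,1\})_+$. Then $a\le\ha+(A-1)_+$ and
\begin{gather}
\label{eq:cost1}
e^\rho W(r-\rho)\ge(a-A)^2,\\
\label{eq:cost2}
e^\rho W(r-\rho)\ge f(\ha)+(a-A-\ha+1)^2.
\end{gather}
\end{lemma}
\begin{proof}
The bound on $a$ is clear. We have $e^\rho W(r-\rho)=2\int_A^a(s-A)(1+A/s)\,ds$. This gives \eqref{eq:cost1}, which is \eqref{eq:cost2} when $\ha=1$. If $1\le A<a$, then $\ha=1+a-A$, and \eqref{eq:cost2} follows from $A/(A+x)\ge1/(1+x)$ for $x\ge0$. If $A<1<a$, then $\ha=a$. The integral over $(A,1)$ is at least $(1-A)^2$, and the integral over $(1,a)$ is at least $f(a)$.
\end{proof}
In particular $f(a)\ge(a-1)^2$ and $\|J-J_0\|^2\le2E(J)$.
\bigskip

\section{The energy estimate on a line}
\label{sec:line}
Let $\cJ$ be the set of Jacobi matrices on $\Z$ with $a_n>0$ and $E(J)<\infty$. Their essential spectrum is $[-2,2]$. Let $\lambda_1^+(J)\ge\lambda_2^+(J)\ge\dots\ge2$ be the min-max values from the top, and let $\lambda_j^-(a,p)=\lambda_j^+(a,-p)$. Since $(a,-p)$ is unitarily equivalent to $-J$, the numbers $-\lambda_j^-(J)$ are the min-max values from the bottom.

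Define $\cE(2\cosh\kappa)=\sinh2\kappa-2\kappa$ for $\kappa\ge0$. Then
\begin{equation}\label{eq:cE}
\cE'(2\cosh\kappa)=2\sinh\kappa,\qquad \cE''(2\cosh\kappa)=\coth\kappa\ge1.
\end{equation}
Put $\Lambda_j^\pm=2\cosh\kappa_j^\pm$, $\sigma_j^\pm=2\sinh\kappa_j^\pm$ and
$$\cG(J)=E(J)-\sum_\pm\sum_{j\le m_\pm}\bigl\{\cE(\Lambda_j^\pm)+\sigma_j^\pm(\lambda_j^\pm(J)-\Lambda_j^\pm)\bigr\}.$$
This functional vanishes on $\cM$. The aim of this section is the following.

\begin{proposition}\label{prop:coercive}
There exists $c>0$ such that $\cG(J)\ge c\dist(J,\cM)^2$ for all $J\in\cJ$.
\end{proposition}

We begin by removing the top eigenvalue. Suppose that $\lambda=\lambda_1^+(J)=2\cosh\kappa>2$ and let $\phi>0$ be the normalized eigenvector. With $A_n=a_n\phi_{n+1}/\phi_n$ and $B_n=a_n\phi_n/\phi_{n+1}$, we have
\begin{equation}\label{eq:AB}
a_n^2=A_nB_n,\qquad p_n=\lambda-A_n-B_{n-1}.
\end{equation}
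Define $\wJ=(\tilde a,\tilde p)$ by $\tilde a_n^2=B_nA_{n+1}$ and $\tilde p_n=\lambda-A_n-B_n$.

\begin{lemma}\label{lem:darboux}
The spectrum of $\wJ$ is that of $J$ with $\lambda$ removed, and
\begin{equation}\label{eq:sumrule}
E(J)=E(\wJ)+\cE(\lambda).
\end{equation}
There is a positive solution $g$ of $\wJ g=\lambda g$, growing as $n\to\pm\infty$, such that
\begin{equation}\label{eq:g}
A_n=\tilde a_{n-1}g_{n-1}/g_n,\qquad B_n=\tilde a_ng_{n+1}/g_n.
\end{equation}
Conversely, let $\wJ\in\cJ$, $\lambda>\lambda_1^+(\wJ)$ and let $g$ be such a solution. Then \eqref{eq:g} and \eqref{eq:AB} define a $J\in\cJ$ with $\lambda_1^+(J)=\lambda$ whose transform is $\wJ$.
\end{lemma}
\begin{proof}
Let $(D\psi)_n=\sqrt{A_n}\,\psi_n-\sqrt{B_n}\,\psi_{n+1}$. Then $\lambda-J=D^*D$ and $\lambda-\wJ=DD^*$. By Poincar\'e's theorem on difference equations, $A_n\to e^{\mp\kappa}$ and $B_n\to e^{\pm\kappa}$ as $n\to\pm\infty$. The solution of $D^*g=0$ satisfies $g_n/g_{n-1}=(B_{n-1}/A_n)^{1/2}$. Hence it grows at both ends and satisfies \eqref{eq:g}. Thus $D^*$ is injective on $\ell^2$, which proves the assertion on the spectrum. With $G_n=\frac12B_n^2-\lambda B_n+B_nA_{n+1}-\log A_{n+1}$, a direct computation gives
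$$\frac12p_n^2+f(a_n)-\frac12\tilde p_n^2-f(\tilde a_n)=G_{n-1}-G_n.$$
Since $G_{-\infty}-G_{+\infty}=\sinh2\kappa-2\kappa$, we have \eqref{eq:sumrule}. For the converse, $A_n$ and $B_n$ have the same limits, so $D$ has a positive null vector in $\ell^2$ and the same identities apply.
\end{proof}

For $\wJ=J_0$ we have $g_n=\cosh\kappa(n-X)$ up to a factor, and $J=S_X$. We can apply Lemma~\ref{lem:darboux} repeatedly, to $(a,p)$ and to $(a,-p)$. This shows that $\cM$ consists of the matrices built from $J_0$ by $m_++m_-$ such steps, and that $E(J)\ge\sum_{j,\pm}\cE(\lambda_j^\pm(J))$. By \eqref{eq:cE},
\begin{equation}\label{eq:Glower}
\cG(J)\ge\frac12\sum_\pm\sum_{j\le m_\pm}(\lambda_j^\pm(J)-\Lambda_j^\pm)^2+\sum_\pm\cE(\lambda^\pm_{m_\pm+1}(J))\ge0.
\end{equation}

Next we show that adding an eigenvalue is a Lipschitz operation, provided the position of the new soliton is chosen correctly.

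\begin{lemma}\label{lem:lip}
Let $\wJ,\wS\in\cJ$ have energies at most $C_0$ and spectra in $(-\infty,\lambda-c_0]$, where $c_0>0$. Let $J$ be obtained from $\wJ$ by adding the eigenvalue $\lambda$. Then one can add $\lambda$ to $\wS$ so that the resulting matrix $S$ satisfies $\|J-S\|\le C\|\wJ-\wS\|$, where $C$ depends only on $C_0$, $c_0$ and $\lambda$.
\end{lemma}
\begin{proof}
The energy bound gives $\tilde a_n+\tilde a_n^{-1}+|\tilde p_n|\le C$. Write $g=g^++g^-$, where $g^\pm$ are positive solutions which decay as $n\to\mp\infty$. Put $h_n^\pm=g^\pm_{n+1}/g_n^\pm$. If $\wJ_{>n}$ and $\wJ_{\le n}$ are the restrictions of $\wJ$ to half lines, then
\begin{gather*}
h_n^-=\tilde a_n(\lambda-\wJ_{>n})^{-1}_{n+1,n+1},\qquad
1/h_n^+=\tilde a_n(\lambda-\wJ_{\le n})^{-1}_{n,n},\\
\tilde a_n(h_n^+-h_n^-)=1/(\lambda-\wJ)^{-1}_{n,n}\ge c_0.
\end{gather*}
Hence $h_n^\pm$ are bounded above and below, and $h_n^+/h_n^-\ge1+c$. The same holds for $\wS$. The entries of all these resolvents decay exponentially off the diagonal, with uniform constants. So the resolvent identity gives
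$$\|h^\pm(\wJ)-h^\pm(\wS)\|_{\ell^2}\le C\|\wJ-\wS\|.$$

Let $l_n=\log(g_n^+/g_n^-)$. Then $c\le l_{n+1}-l_n\le C$ and
$$\frac{g_{n+1}}{g_n}=\frac{e^{l_n}h_n^++h_n^-}{e^{l_n}+1}.$$
Choose $n_0$ with $|l_{n_0}|\le C$, and normalize the two solutions for $\wS$ so that $l_{n_0}(\wS)=l_{n_0}(\wJ)$. By the Schwarz inequality, $|l_n(\wJ)-l_n(\wS)|\le C|n-n_0|^{1/2}\|\wJ-\wS\|$. The derivative of $e^l/(e^l+1)$ is $O(e^{-c|n-n_0|})$ between these two values. Thus the two sequences $g_{n+1}/g_n$ differ by $O(\|\wJ-\wS\|)$ in $\ell^2$. The lemma follows from \eqref{eq:g} and \eqref{eq:AB}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coercive}]
We use induction on $m_++m_-$. If this number is $0$, then $\cG=E\ge\frac12\|J-J_0\|^2$. Otherwise we may assume $m_+\ge1$ by symmetry. By \eqref{eq:Glower} and the definition of $\cG$, we have $E(J)\lesssim1+\cG(J)$. Since $\dist(J,\cM)^2\lesssim1+E(J)$, it suffices to consider the case where $\cG(J)$ is small.

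By \eqref{eq:Glower}, $\lambda_1^+(J)=\Lambda_1^++O(\cG(J)^{1/2})$, and this eigenvalue is uniformly separated from the rest of the spectrum. Its eigenvector satisfies
$$\lambda_1^+(J)-2\le\la(J-J_0)\phi,\phi\ra\lesssim\|\phi\|_{\ell^4}^2.$$
The function $\theta\mapsto\lambda_1^+(a,p+\theta\phi^2)$ has derivative $\|\phi\|_{\ell^4}^4\gtrsim1$ at $0$, and its second derivative is bounded near $0$. Hence there is $\theta=O(\cG(J)^{1/2})$ such that $J'=(a,p+\theta\phi^2)$ satisfies $\lambda_1^+(J')=\Lambda_1^+$.

The sums $\lambda_1^\pm+\dots+\lambda_j^\pm$ are convex functions of $J$ by Ky Fan's principle, and $\sigma_j^\pm$ decreases in $j$. Therefore
$$\cG(a,p+\theta\phi^2)+\cG(a,p-\theta\phi^2)\le2\cG(J)+\theta^2\|\phi\|_{\ell^4}^4.$$
As $\cG\ge0$, we get $\cG(J')\lesssim\cG(J)$.

Let $\wJ$ be the transform of $J'$. Let $\widetilde\cG$ and $\widetilde\cM$ correspond to the list of parameters without $\kappa_1^+$. By Lemma~\ref{lem:darboux}, $\widetilde\cG(\wJ)=\cG(J')$. The induction hypothesis gives $\wS\in\widetilde\cM$ with $\|\wJ-\wS\|^2\lesssim\cG(J)$. Lemma~\ref{lem:lip} then gives $S\in\cM$ with $\|J'-S\|^2\lesssim\cG(J)$. Since $\|J-J'\|\le|\theta|$, the proof is complete.
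\end{proof}
\bigskip

\section{Proof of Theorem~\ref{thm:energy} and Corollary~\ref{cor:mod}}
\label{sec:thm1}
We first note that the Cauchy problem for $u-S$ is globally well-posed in $\cH$. Indeed, $\|r-r^S\|_{L^\infty}\lesssim\|u-S\|_\cH$, so the nonlinearity is locally Lipschitz. Moreover,
$$\frac d{dt}\cD(u|S)=\sum_n\int(\pd_te^{r_n^S})W(r_n-r_n^S)\,dy\lesssim\cD(u|S).$$
A bound on $\cD(u|S)$ controls $\|r-r^S\|_{L^\infty}$ by the one-dimensional Sobolev inequality, and hence controls $\|u-S\|_\cH$. The speed of propagation in $y$ is at most $1$.

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Smooth compactly supported data are dense in $\cH$. Both sides of \eqref{eq:OS} depend continuously on the data, so we may assume that $u(0)-S(0)$ is of this kind. Fix $t_0$ and choose $y_1=-y_0$ so large that $u(t)=S(t)$ for $|y|\ge y_1-1$ and $|t|\le|t_0|$.

Let $\phi_j(t)$ be the normalized eigenvector of $J(S(t))$ for $\Lambda_j^+$, with $\pd_t\phi_j=M\phi_j$. For $j\le m_+$, put
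$$\cT_j^+=e^{-(y_1-y_0)(\Lambda_1^++\dots+\Lambda_j^+)/2}\det\bigl(\la\phi_i,U(y_1,y_0)\phi_k\ra\bigr)_{i,k\le j}.$$
At $y_0$ and $y_1$, the operator $M$ is the skew-adjoint operator of $S$. Thus \eqref{eq:lax} shows that $\cT_j^+$ does not depend on $t$. Time reversal replaces $(a,p)$ by $(a,-p)$, and gives in the same way conserved quantities $\cT_j^-$ for $j\le m_-$.

Identify $\bigwedge^j\ell^2$ with $\ell^2(\{n_1<\dots<n_j\})$. The operator induced by $J$ has diagonal entries $p_{n_1}+\dots+p_{n_j}$. Its off-diagonal entries are the positive numbers $a_n$, one for each allowed step of a single particle. The top of its spectrum is $\lambda_1^+(J)+\dots+\lambda_j^+(J)$. By the Perron--Frobenius theorem, $\Phi=\phi_1\wedge\dots\wedge\phi_j$ has constant sign. The determinant in $\cT_j^+$ equals $\la\Phi,(\bigwedge^jU)\Phi\ra$. Hence it has a representation like \eqref{eq:path} by $j$ non-colliding paths. In particular $\cT_j^\pm>0$, and $\log\cT_j^\pm$ is a convex function of $(r,p)$ which vanishes at $S$. Applying \eqref{eq:lognorm} on the exterior power, we have
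\begin{equation}\label{eq:Tupper}
2\log\cT_j^\pm\le\int_\R\sum_{i\le j}\bigl(\lambda_i^\pm(J(u(t)))-\Lambda_i^\pm\bigr)\,dy.
\end{equation}
On the other hand, a convex function lies above its tangent. Computing the tangent at $S(0)$ by Duhamel's formula, we obtain
\begin{equation}\label{eq:Tlower}
2\log\cT_j^\pm\ge\int_\R\sum_{i\le j}d\lambda_i^\pm[u(0)-S(0)]\,dy,
\end{equation}
where $d$ denotes the differential at $S(0)$ in the variables $(r,p)$ on a line.

Let $\sigma^\pm_{m_\pm+1}=0$ and
$$\cL=\int_\R\Bigl\{E(J(u))-E(J(S))+\frac12\|\pd_yq\|_{\ell^2}^2\Bigr\}\,dy
-2\sum_\pm\sum_{j\le m_\pm}(\sigma_j^\pm-\sigma_{j+1}^\pm)\log\cT_j^\pm.$$
The integral is conserved because the energy flux $\sum_np_n\pd_yq_n$ vanishes at $y_0$ and $y_1$. So $\cL$ is conserved. The coefficients $\sigma_j^\pm-\sigma_{j+1}^\pm$ are positive, and \eqref{eq:Tupper} gives
$$\cL\ge\int_\R\Bigl\{\cG(J(u(t_0)))+\frac12\|\pd_yq(t_0)\|_{\ell^2}^2\Bigr\}\,dy.$$
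Since $J(S(0))$ minimizes $\cG$, we have $dE=\sum_{j,\pm}\sigma_j^\pm d\lambda_j^\pm$ there. Hence \eqref{eq:Tlower} gives
$$\cL\le\int_\R\Bigl\{E(J(u(0)))-E(J(S(0)))-dE[u(0)-S(0)]+\frac12\|\pd_yq(0)\|_{\ell^2}^2\Bigr\}\,dy=\cD(u(0)|S(0)).$$
Now \eqref{eq:OS} follows from Proposition~\ref{prop:coercive}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mod}]
(i) Fix $t$ and let $d(y)=\inf_X\|a(y)-a^X\|_{\ell^2}$. Then
$$|d'|\le\|\pd_ya\|_{\ell^2}\le(\cosh\kappa+d)\|\pd_yq\|_{\ell^2}.$$
By \eqref{eq:OS}, the function $\log(1+d/\cosh\kappa)$ is $O(\cD^{1/2})$ in $H^1(\R)$. So $\sup d\lesssim\cD^{1/2}$.

The curve $X\mapsto a^X$ is smooth and invariant under lattice shifts. Both $\|a^X-a^{X'}\|_{\ell^2}$ and $\|S_X-S_{X'}\|$ are comparable to $\min\{1,|X-X'|\}$. Thus the parameter $X(a)$ of the nearest point is defined in a uniform neighborhood of the curve, with bounded first and second derivatives. Put $X(t,y)=X(a(t,y))$. The triangle inequality gives $\|J-S_X\|\lesssim\dist(J,\cM)$, and the chain rule gives $|\pd_yX|\lesssim\|\pd_yq\|_{\ell^2}$. Finally $\pd_ta_n=\frac12a_n(p_n-p_{n+1})$, so $\pd_tX$ is a Lipschitz function of $J$. It equals $\sinh\kappa/\kappa$ on $\cM$. Hence $|\pd_tX-\sinh\kappa/\kappa|\lesssim\|J-S_X\|$, and (i) follows from \eqref{eq:OS}.

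(ii) Multiply $(w_0,w_1)$ by a cut-off function of $y$ which equals $1$ for $|y|\le R+|t|$ and vanishes for $|y|\ge R+|t|+1$. This does not change $u(t)$ on $|y|\le R$. Since $W(\theta r)\le W(r)$ for $\theta\in[0,1]$, Theorem~\ref{thm:energy} gives
$$\int_{-R}^Re(t,y)\,dy\lesssim\int_{|y|\le R+|t|+1}e_0(y)\,dy.$$
Divide by $2R$ and let $R\to\infty$.
\end{proof}
\bigskip

\section{The Gibbs measure}
\label{sec:gibbs}
From now on the domain is $\Z_N\times\T_L$ with $N\ge3$ and $L\ge1$. Let $\cX$ be the space of $(q,p)$ such that $q$ is continuous, taken modulo a common constant, and each $p_n$ is a distribution with a continuous primitive on $[0,L]$. With the supremum norms of $q$ and of the primitives, $\cX$ is a separable Banach space.

Let $\mu_0$ be the product of the following measures: white noise of variance $T$ for each $p_n$; the Gaussian measure of covariance $T(-\pd_y^2)^{-1}$ for the mean zero part of each $q_n$; and Lebesgue measure for the means of the $q_n$, modulo a common constant. Define probability measures on $\cX$ by
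$$d\mu\propto\exp\Bigl(-\frac1T\sum_n\int W(r_n)\,dy\Bigr)d\mu_0,\qquad
d\mu_K\propto\exp\Bigl(-\frac1T\sum_n\int W(\Pi_Kr_n)\,dy\Bigr)d\mu_0,$$
where $\Pi_K$ is the Fej\'er operator of order $K$ in $y$. By Jensen's inequality, both densities are dominated by an integrable function of the means of the $r_n$. So $\mu_K\to\mu$ in total variation. The measure $\mu$ is log-concave and translation invariant. Under $\mu$, the fields $p$ and $q$ are independent, and $\bE r_n=0$ because $\sum_nr_n=0$.

We define the partition function by
$$Z(a,p)=\Tr U(L,0).$$
It is the integral \eqref{eq:path} over closed paths. That formula involves only finitely many increments of the primitives of $p$ for each path. So it defines $Z$ as a continuous positive function on $\cX$.

\begin{lemma}\label{lem:flow}
For $\mu$-almost all data, \eqref{eq:toda} has a unique solution in $C(\R;\cX)$. The flow preserves $\mu$ and $Z$.
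\end{lemma}
\begin{proof}
In this proof constants may depend on $N$, $L$, $T$ and $t$. By d'Alembert's formula, the free wave group is strongly continuous on $\cX$. Let $F(q)$ be the right hand side of \eqref{eq:toda}. It is locally Lipschitz, so \eqref{eq:toda} is locally well-posed in $\cX$. By \eqref{eq:lax}, $Z$ is conserved for smooth solutions, and hence for all solutions by approximation.

Let $u_K$ solve the equation with $F(q)$ replaced by $\Pi_KF(\Pi_Kq)$. This system is the product of a finite dimensional Hamiltonian system and the free flow on high modes. It is globally solvable and preserves $\mu_K$. The operators $\Pi_K$ are contractions on continuous functions and converge strongly. So $u_K\to u$ in $C(I;\cX)$ on every compact interval $I$ on which $u$ exists. Duhamel's formula gives
$$\sup_{|s|\le t}\|u_K(s)\|_\cX\le C\|u(0)\|_\cX+C\int_{-t}^t\|F(\Pi_Kq_K(s))\|_{L^1}\,ds.$$
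By invariance, the $\mu_K$-expectation of the right hand side is bounded uniformly in $K$. Since $\mu_K\to\mu$ in total variation, with $\mu$-probability at least $1-C/R$ the left hand side is at most $R$ for infinitely many $K$. On this event $\|u(s)\|_\cX\le R$ as long as $u$ exists in $[-t,t]$, so $u$ exists on all of $[-t,t]$. Letting $R\to\infty$, we get global existence. The invariance of $\mu$ follows by letting $K\to\infty$.
\end{proof}

Let $\Ent(\nu|\mu)=\int\log(d\nu/d\mu)\,d\nu$. We use the following transport inequality \cite{BL,CE}. If $e^{-V}$ is a probability density on $\R^d$ with $V$ smooth and convex, and $\nu$ is a probability measure, then there is a coupling of $\xi\sim e^{-V}$ and $u\sim\nu$ such that
\begin{equation}\label{eq:transport}
\bE\bigl[V(u)-V(\xi)-\nabla V(\xi)\cdot(u-\xi)\bigr]\le\Ent(\nu|e^{-V}).
\end{equation}

\begin{lemma}\label{lem:transport}
If $\Ent(\nu|\mu)<\infty$, there is a coupling of $u\sim\nu$ and $\xi\sim\mu$ with
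$$\bE\,\cD(u|\xi)\le T\Ent(\nu|\mu).$$
The same holds when $W(r)$ is replaced by $r^2/2$ in the definition of $\mu$ and the last term of \eqref{eq:D} is replaced by $(r_n-r_n^v)^2/2$.
\end{lemma}
\begin{proof}
Suppose first that $d\nu/d\mu=\varrho$ is bounded and depends on finitely many Fourier modes. Let $\nu_K$ be the normalization of $\varrho\mu_K$. Then $\nu_K\to\nu$ in total variation and $\Ent(\nu_K|\mu_K)\to\Ent(\nu|\mu)$. For large $K$, apply \eqref{eq:transport} to the modes of order at most $K$, and couple the other modes identically. The resulting cost is $T^{-1}\cD$, with $r$ replaced by $\Pi_Kr$ in the last term of \eqref{eq:D}.

These couplings are tight. Along a subsequence we may assume that they converge almost surely in $\cX^2$. The potential term of the cost then converges, and the two quadratic terms are lower semicontinuous. Fatou's lemma proves the claim for such $\varrho$.

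A general $\varrho$ is approximated in $L^1(\mu)$ by truncating and normalizing, and then taking conditional expectations on finitely many modes. The upper limit of the entropies is at most $\Ent(\nu|\mu)$, and the same limiting argument applies. The proof in the quadratic case is identical.
\end{proof}

For a state $\xi$, put $g_n(y)=|a_n^\xi(y)-1|+|a_n^\xi(y)-1|^2$.

\begin{lemma}\label{lem:moments}
Let $C_1>0$. There exist $T_0$ and $C$, independent of $N$ and $L$, such that for $T\le T_0$ and $\xi\sim\mu$,
\begin{gather}
\label{eq:EW}
\bE\,W(r_n^\xi(y))\le CT,\\
\label{eq:expmom}
\log\bE\exp\Bigl(\frac{C_1}{\sqrt T}\int_{\T_L}g_{\gamma(y)}(y)\,dy\Bigr)\le CL\quad\text{for every fixed path $\gamma$.}
\end{gather}
\end{lemma}
\begin{proof}
Let $\mu'$ be the Gaussian measure obtained by replacing $W$ with $r^2/2$, and let $\zeta\sim\mu'$. In Fourier variables,
$$\bE(r_n^\zeta(y))^2=\frac T{NL}\sum_{k\ne0}\sum_\eta\frac{4\sin^2(k/2)}{4\sin^2(k/2)+\eta^2}\lesssim T,$$
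where $k\in(2\pi/N)\Z_N$ and $\eta\in(2\pi/L)\Z$. Hence $\bE W(r^\zeta)\lesssim T$.

Write $\la\cdot\ra$ for the expectation of the average over $\Z_N\times\T_L$. The normalizing constants cancel in the sum of the two relative entropies, and
$$\frac T{NL}\{\Ent(\mu|\mu')+\Ent(\mu'|\mu)\}=\bigl\la\tfrac12(r^\xi)^2-W(r^\xi)\bigr\ra+\bigl\la W(r^\zeta)-\tfrac12(r^\zeta)^2\bigr\ra.$$
By Lemma~\ref{lem:transport} for $\mu'$, the left hand side is at least $\frac12\la(r^\xi-r^\zeta)^2\ra$ for some coupling. Therefore
$$\la W(r^\xi)\ra\le\la W(r^\zeta)\ra+\la r^\xi r^\zeta\ra\lesssim T+\sqrt T\,\la(r^\xi)^2\ra^{1/2}.$$
The law of $r_n^\xi(y)$ is log-concave, so its $L^2$ and $L^1$ norms are comparable \cite{Bor}. Also $|r|\lesssim W(r)^{1/2}+W(r)$. Thus $w=\la W(r^\xi)\ra$ satisfies $w\lesssim T+\sqrt T(\sqrt w+w)$. This proves \eqref{eq:EW} for small $T$. It follows that $\bE g_n(y)\lesssim\sqrt T$.

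Let $\Phi(\xi)$ be the exponent in \eqref{eq:expmom}. We have $\log\bE e^\Phi=\sup_\nu\{\int\Phi\,d\nu-\Ent(\nu|\mu)\}$. Given $\nu$, take the coupling of Lemma~\ref{lem:transport} and put $\alpha=a^u-a^\xi$. Then $g(u)\le2g(\xi)+|\alpha|+2\alpha^2$, and $\cD(u|\xi)\ge\sum_n\int\alpha_n^2\,dy$ by \eqref{eq:cost1}. Hence
$$\int\Phi\,d\nu-\Ent(\nu|\mu)\le\frac{2C_1L}{\sqrt T}\,\bE g+L\sup_{\alpha\in\R}\Bigl\{\frac{C_1}{\sqrt T}(|\alpha|+2\alpha^2)-\frac{\alpha^2}T\Bigr\}\le CL.\qedhere$$
\end{proof}
\bigskip

\section{Estimates of the partition function}
\label{sec:Z}
In this section we bound $Z$ from above for a state $u$ that is coupled to $\xi\sim\mu$. We fix $\kappa$ and write
$$\Lambda=2\cosh\kappa,\quad\sigma=2\sinh\kappa,\quad\cE_0=\cE(\Lambda),\quad\eta_0=(\Lambda-2)/2.$$
On each line we define the Jacobi matrix of the remainder by
$$K(y)=(\ha,\hat p),\qquad\ha_n=1+(a_n-\max\{a_n^\xi,1\})_+,\qquad\hat p_n=p_n-p_n^\xi.$$
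By \eqref{eq:cost2},
\begin{equation}\label{eq:Dsplit}
\cD(u|\xi)\ge\int_{\T_L}\Bigl\{E(K)+\|J(u)-J(\xi)-(K-J_0)\|^2+\frac12\|\pd_yq-\pd_yq^\xi\|_{\ell^2}^2\Bigr\}\,dy.
\end{equation}
The next lemma says that the noise contributes only $O(\sqrt T)$ per unit length to $\log Z$. No independence between $K$ and $\xi$ is assumed. The extra terms $\vartheta$, $V$ and $g$ will be used to locate the crest.

\begin{lemma}\label{lem:Zupper}
Suppose that $\bE\cD(u|\xi)\le C_0L$. Let $\vartheta\in\{1,2\}$, $m\in\Z_N$, and let $V_n(y)$ be a random potential with $0\le V\le\eta_0$. If $T$ is small, then
$$\bE\log Z(\vartheta a,\,p+V+2g_{\cdot+m})\le\frac12\,\bE\int_{\T_L}\lambda(\vartheta\ha,\hat p+V)\,dy+C(\sqrt TL+\log N),$$
where $C$ depends only on $\kappa$ and $C_0$.
\end{lemma}
\begin{proof}
Let $\delta=\sqrt T\le\frac12$ and $\theta=1/(1-\delta)$. Let $\cN_n=C_2(g_n+g_{n-1})$, with $C_2$ to be chosen. Split the potential as
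$$p+V+2g_{\cdot+m}=(\hat p+V-\cN)+(p^\xi+\cN+2g_{\cdot+m}).$$
H\"older's inequality in \eqref{eq:path} gives $Z(\vartheta a,p+V+2g_{\cdot+m})\le Z_1^{1-\delta}Z_2^\delta$, where
$$Z_1=Z\bigl((\vartheta a)^\theta,\theta(\hat p+V-\cN)\bigr),\qquad Z_2=Z\bigl(1,\delta^{-1}(p^\xi+\cN+2g_{\cdot+m})\bigr).$$

The factor $Z_2$ depends only on $\xi$, and we take its expectation path by path. For a fixed path, the white noise contributes $\exp(TL/8\delta^2)=e^{L/8}$. The three terms containing $g$ are independent of $p^\xi$. They contribute at most $e^{CL}$ by \eqref{eq:expmom} and H\"older's inequality. Since $Z(1,0)\le Ne^L$, we obtain
\begin{equation}\label{eq:Z2}
\bE\log Z_2\le\log\bE Z_2\le\log N+CL.
\end{equation}

To estimate $Z_1$, let $e_n=(a_n^\xi-1)_+$, so that $a\le\ha+e$. For $x\ge1$ we have $x^{\theta-1}\le1+2\delta x$. Hence
$$a^\theta\le\ha^\theta+\theta e(\ha+e)^{\theta-1}\le\ha+C\delta\ha^2+Cg,\qquad
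(\vartheta a)^\theta\le\vartheta\ha+C\delta\ha^2+C_2g,$$
for an absolute constant $C_2$. The top eigenvalue is increasing in the off-diagonal entries. Moreover,
$$2C_2\sum_ng_n\psi_n\psi_{n+1}\le\sum_n\cN_n\psi_n^2,$$
so the term $C_2g$ is absorbed by $-\theta\cN$. Since $\sup_n(\ha_n^2+|\hat p_n|)\lesssim1+E(K)$, it follows that
$$\lambda\bigl((\vartheta a)^\theta,\theta(\hat p+V-\cN)\bigr)\le\lambda(\vartheta\ha,\hat p+V)+C\delta(1+E(K)).$$
We also have $|\lambda(\vartheta\ha,\hat p+V)|\lesssim1+E(K)$. By \eqref{eq:lognorm} and $\Tr U\le N\|U\|$,
$$(1-\delta)\log Z_1\le\log N+\frac12\int_{\T_L}\lambda(\vartheta\ha,\hat p+V)\,dy+C\delta\int_{\T_L}(1+E(K))\,dy.$$
Taking expectations and using \eqref{eq:Dsplit} and \eqref{eq:Z2}, we obtain the lemma.
\end{proof}

We now transfer Proposition~\ref{prop:coercive} from $\Z$ to $\Z_N$.

\begin{lemma}\label{lem:cycle}
For large $N$ and every Jacobi matrix $K=(\ha,\hat p)$ on $\Z_N$,
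\begin{equation}\label{eq:cycle}
E(K)-\cE_0-\sigma(\lambda(K)-\Lambda)\ge c\min_X\|K-J_0-s_X\|^2-\frac CN(1+E(K)).
\end{equation}
If $V_n=\eta_0\mathbf 1_{\{\dist(n,X)>R\}}$, then
\begin{equation}\label{eq:far}
\lambda(J_0+s_X+V)\le\Lambda+C(e^{-2\kappa R}+N^{-1}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi$ be the normalized top eigenvector of $K$. There is a bond $(n,n+1)$ with $\psi_n^2+\psi_{n+1}^2\le2/N$. Cut the circle at this bond, and extend the remaining entries by those of $J_0$ to a matrix $K'$ on $\Z$. Then $E(K')=E(K)-f(\ha_n)$. Using $\psi$ as a test vector, we get $\lambda(K')\ge\lambda(K)-2\ha_n/N$. By Proposition~\ref{prop:coercive} for one soliton, the left hand side of \eqref{eq:cycle} is at least
$$c\|K'-S_X\|^2+f(\ha_n)-C(1+E(K))/N$$
for some $X\in\R$. The entries of $S_X-J_0$ at the site $k$ are comparable to $e^{-2\kappa|k-X|}$. So their $\ell^1$ norm outside the cut circle is bounded by a multiple of their $\ell^2$ norm there, which is at most $\|K'-S_X\|$. Hence $\|K-J_0-s_X\|\lesssim\|K'-S_X\|+|\ha_n-1|$, and \eqref{eq:cycle} follows.

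For \eqref{eq:far}, we cut in the same way at a bond whose distance from $X$ is at least $N/4$. Up to an error $O(1/N)$, it then suffices to bound $\lambda(S_X+V)$ on $\Z$, with $V_n=\eta_0\mathbf 1_{\{|n-X|>R\}}$. Let $\phi$ be the top eigenvector of $S_X$, which satisfies $\phi_n^2=p_n^X/\sigma$. On $\phi^\perp$ we have $S_X\le2$. For a unit vector $\psi=\beta\phi+\psi^\perp$,
$$\la(S_X+V)\psi,\psi\ra\le\Lambda\beta^2+(2+2\eta_0)\|\psi^\perp\|^2+2\la V\phi,\phi\ra\le\Lambda+Ce^{-2\kappa R}.\qedhere$$
\end{proof}
\bigskip

\section{Proof of Theorem~\ref{thm:thermal}}
\label{sec:thm2}
The exponential decay of the soliton gives
\begin{equation}\label{eq:Sbar}
E(J(\bar S))=\cE_0+O(1/N),\qquad\lambda(J(\bar S))\ge\Lambda-C/N.
\end{equation}
For the second estimate, use the eigenvector of $S_0$, restricted to one period, as a test vector.

Let $\nu_t$ be the law of $u(t)$. The measure $\nu_0$ is the shift of $\mu$ by $\bar S$. By the Cameron--Martin formula it is absolutely continuous with respect to $\mu$, so Lemma~\ref{lem:flow} applies, and
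\begin{align*}
T\Ent(\nu_0|\mu)&=\bE\sum_n\int_{\T_L}\Bigl\{\frac12\bar p_n^2+\bar p_np_n^{\xi_0}+W(r_n^{\xi_0}+\bar r_n)-W(r_n^{\xi_0})\Bigr\}\,dy\\
&=L\sum_n\Bigl\{\frac12\bar p_n^2+\bigl(\bE e^{r^{\xi_0}}\bigr)W(\bar r_n)\Bigr\}.
\end{align*}
Here we used $\sum_n\bar r_n=0$. By \eqref{eq:EW}, $\bE e^{r^{\xi_0}}=1+\bE W(r^{\xi_0})=1+O(T)$. The flow is invertible and preserves $\mu$, so $\Ent(\nu_t|\mu)=\Ent(\nu_0|\mu)$. Thus Lemma~\ref{lem:transport} provides a coupling of $u=u(t)$ with $\xi\sim\mu$ such that
\begin{equation}\label{eq:budget}
\bE\cD(u|\xi)\le L(\cE_0+C\eps).
\end{equation}

Next, $\log Z$ is conserved and is convex in $(r,p)$, and $(r^{\xi_0},p^{\xi_0})$ has mean zero. By Jensen's inequality and \eqref{eq:Sbar},
\begin{equation}\label{eq:Zlower}
\bE\log Z(u)=\bE\log Z(\bar S+\xi_0)\ge\log Z(\bar S)\ge\frac L2(\Lambda-C\eps).
\end{equation}
Since $Z$ is increasing in the potential, Lemma~\ref{lem:Zupper} with $\vartheta=1$ and $V=0$ gives
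\begin{equation}\label{eq:lamlower}
\bE\int_{\T_L}(\lambda(K)-\Lambda)\,dy\ge-C\eps L.
\end{equation}

Let $X(y)$ be a measurable choice of a minimizer in \eqref{eq:cycle} for $K=K(y)$, and let $d(y)=\|K(y)-J_0-s_{X(y)}\|$. We integrate \eqref{eq:cycle} and combine it with \eqref{eq:Dsplit} and \eqref{eq:budget}. This yields
\begin{multline}\label{eq:main}
\bE\int_{\T_L}\Bigl\{c\,d^2+\|J(u)-J(\xi)-(K-J_0)\|^2+\frac12\|\pd_yq-\pd_yq^\xi\|_{\ell^2}^2\Bigr\}\,dy\\
+\sigma\,\bE\int_{\T_L}(\lambda(K)-\Lambda)\,dy\le C\eps L.
\end{multline}
By \eqref{eq:lamlower} and the triangle inequality, we obtain \eqref{eq:TS}. We also obtain
\begin{equation}\label{eq:lamupper}
\bE\int_{\T_L}d^2\,dy\lesssim\eps L,\qquad\bE\int_{\T_L}\lambda(K)\,dy\le L(\Lambda+C\eps).
\end{equation}

It remains to construct the crest. Given $(u,\xi)$, sample a closed path $\gamma$ from the polymer measure of $u$, that is, from the integrand of \eqref{eq:path} divided by $Z(u)$. Suppose that $Z'$ is obtained from $Z(u)$ by inserting a factor $e^{Y(\gamma)}$ in the integrand. Jensen's inequality and \eqref{eq:Zlower} give
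\begin{equation}\label{eq:tilt}
\bE Y(\gamma)\le\bE\log Z'-\bE\log Z(u)\le\bE\log Z'-\frac{L\Lambda}2+C\eps L.
\end{equation}
We use this three times, estimating $Z'$ by Lemma~\ref{lem:Zupper}.

First take $Z'=Z(2a,p)$. Then $Y$ is $\log2$ times the number of jumps. Since $\lambda(2\ha,\hat p)\lesssim1+E(K)$, we get the first estimate of \eqref{eq:crest}.

Next take $Z'=Z(a,p+V)$ with $V_n(y)=\eta_0\mathbf 1_{\{\dist(n,X(y))>R\}}$. Then $Y$ is $\eta_0/2$ times the measure of the set in \eqref{eq:crest}. By \eqref{eq:far},
$$\lambda(\ha,\hat p+V)\le\Lambda+C\bigl(d(y)+e^{-2\kappa R}+N^{-1}\bigr).$$
The second estimate of \eqref{eq:crest} now follows from \eqref{eq:tilt} and \eqref{eq:lamupper}.

Finally take $Z'=Z(a,p+2g_{\cdot+m})$. Then $Y=\int g_{\gamma(y)+m}(y)\,dy$, and \eqref{eq:tilt} and \eqref{eq:lamupper} give \eqref{eq:quiet}. None of the constants depends on $t$, $T$, $N$ or $L$. This completes the proof of Theorem~\ref{thm:thermal}.\qed
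\bigskip

\end{document}
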